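# The Gross–Prasad multiplicity formula for tempered representations of unitary groups: a proof without the trace formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beuzart-Plessis, following Waldspurger, expressed the Gan–Gross–Prasad multiplicity of two tempered representations of $p$-adic unitary groups as an integral of germs of their characters. We give a short proof of this formula, in every codimension and every residual characteristic. An explicit projector shows that the multiplicity is a finite alternating sum of multiplicities for compact groups. We evaluate this sum by descent and homogeneity. Multiplicity one in tempered $L$-packets follows, under the same hypotheses as in the original work.

## Introduction

Let $E/F$ be a quadratic extension of $p$-adic fields, with $p$ arbitrary, and let $\psi$ be a nontrivial character of $F$. We identify algebraic groups with their groups of $F$-points. Consider a nondegenerate hermitian space with an orthogonal decomposition
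$$V=W\oplus Ev_0\oplus\mathbb H^r,$$
where $\mathbb H^r$ has a basis $(v_{\pm i})_{1\le i\le r}$ with $(v_i,v_j)=\delta_{i,-j}$. Put $G=U(V)$ and $H=U(W)$. Let $U$ be the unipotent radical of the stabilizer of the flag generated by $v_r,\dots,v_1$. Constants $\xi_i\in F^\times$ define the generic character $\xi(u)=\psi\big(\mathrm{tr}_{E/F}\sum_{i=0}^{r-1}\xi_i(uv_i,v_{-i-1})\big)$ of $U$. For representations $\pi$ of $G$ and $\sigma$ of $H$, put
$$m(\pi,\sigma)=\dim\mathrm{Hom}_{HU}(\pi,\sigma\otimes\xi).$$

When $G$ and $H$ are quasi-split, denote them by $G_i,H_i$. Denote by $G_a,H_a$ the groups obtained on replacing $W$ by the other hermitian space of its dimension. Let $\Pi_i,\Sigma_i,\Pi_a,\Sigma_a$ be corresponding tempered $L$-packets of these four groups, subject to the hypotheses recalled in 10.1. The index $a$ is absent if $W=0$.

**Theorem 1.** *The sum of the multiplicities $m(\pi,\sigma)$ over $(\Pi_i\times\Sigma_i)\sqcup(\Pi_a\times\Sigma_a)$ is $1$.*

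This is a consequence of the main theorem, which is unconditional. Consider the orthogonal decompositions $W=W'\oplus W''$ for which $U(W'')$ and $U(W''\oplus Ev_0\oplus\mathbb H^r)$ are quasi-split, and the compact maximal tori $T$ of $U(W')$. Let $\mathcal T$ be a set of representatives for the finitely many $H$-conjugacy classes of such tori. Give each $T$ the Haar measure of mass $1$, and put $W(H,T)=N_H(T)/Z_H(T)$. Let $D^G,D^H$ be the Weyl discriminants, and put
$$\Delta(t)=\big|N_{E/F}\det(1-t\mid W/\ker(1-t))\big|.$$
Finally, let $c_\pi(t)$ be the average of the coefficients of the regular nilpotent orbits in the expansion of the character $\theta_\pi$ at $t$.

**Theorem 2.** *Let $\pi$ and $\sigma$ be irreducible and tempered. The integrals below converge absolutely for $s>0$, each limit exists, and*
$$m(\pi,\sigma)=\sum_{T\in\mathcal T}|W(H,T)|^{-1}\lim_{s\to0^+}\int_T c_\pi(t)c_{\sigma^\vee}(t)D^H(t)^{1/2}D^G(t)^{1/2}\Delta(t)^{s-1/2}\,dt.$$

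Both theorems are due to Beuzart-Plessis [B1], who adapted Waldspurger's work on orthogonal groups [W1], [W2]. He later gave a streamlined proof in [B2]. These proofs compare two expansions of a local trace formula. They rely on weighted orbital integrals, the Plancherel formula, Arthur's theory of elliptic characters and long series of estimates. The proof below uses none of these, nor the multiplicity one theorem.

One reduces to $r=0$. The group $H$ then acts on the simplicial complex $\mathcal B$ of self-dual norms of $W$. A cell $C$ has a compact stabilizer $H_C$ and determines congruence subgroups $K_{C,N}$ of $G$. We prove that, for $N$ large,
$$m(\pi,\sigma)=\sum_{C\in H\backslash\mathcal B}(-1)^{\dim C}\dim\mathrm{Hom}_{H_C}(\pi^{K_{C,N}},\sigma).$$
Temperedness enters only through the integrability of matrix coefficients over $H$. The right side involves the two characters only on a compact set, so it can be localized. After descent to a Lie algebra it does not depend on the cutoff used to define it, and it is therefore homogeneous. This determines it up to one constant, which an induced representation fixes.

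Several ideas are borrowed.

- Alternating sums of idempotents over a building come from Schneider–Stuhler [SS], Meyer–Solleveld [MS] and Bezrukavnikov–Kazhdan–Varshavsky [BKV]. We sum idempotents of $G$ over a complex attached to $H$.
- The computation of orbital integrals as Euler characteristics is Kottwitz's [K]. The iteration in 2.2 is a geometric form of an algorithm of Bédard and Lusztig [Lu].
- Lemma 4.1.1 is modelled on the local trace formula of [Z]. Lemma 4.1.2 is a wave front argument in the sense of [He], and Lemma 4.2.1(ii) is related to the stability condition of [NV].
- The scheme "descent, homogeneity, one constant", the computation of Section 7 and the deduction of Theorem 1 follow [W1], [W2], [B1], [B2].

Prasad [P] conjectured that the integral formula computes an Euler–Poincaré characteristic of Ext groups. R. Chen [C] proved the vanishing theorem which, combined with Theorem 2, confirms this. Prasad's viewpoint suggested our alternating sum, but we use neither result.

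Section 1 collects general facts about characters. Section 2 describes $\mathcal B$ and proves a cancellation lemma. Section 3 defines the alternating sum $J_N$ and states its geometric and spectral expansions. Sections 4 to 6 establish the geometric expansion up to a constant. Section 7 treats parabolic induction, and Section 8 the spectral expansion. Theorem 2 is proved in Section 9 and Theorem 1 in Section 10.

## 1. Groups, measures, notation

### 1.1 Groups

Let $\varpi$ be a uniformizer of $F$, and extend the normalized absolute value of $F$ to $\overline F$. An endomorphism is *integral* if its eigenvalues have absolute value at most $1$. Tempered representations are unitary and of finite length.

In 1.1 and 1.2, $G$ is any product of unitary and general linear groups over extensions of $F$. The centralizer $G_x$ of a semisimple element is then connected and of the same kind. We write $g\cdot X$ for conjugation and put $\delta(G)=\dim G-\mathrm{rank}\,G$. Lie algebras carry the trace form $\langle\,,\rangle$ and the self-dual measure. Haar measures on groups correspond to these under the exponential.

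For $x$ semisimple, there are arbitrarily small invariant, open and closed neighbourhoods $\omega$ of $0$ in $\mathfrak g_x$ with the following properties ([HC], [W1, 3.1]). The map $(g,X)\mapsto g\cdot xe^X$ identifies $G\times^{G_x}\omega$ with an open and closed subset $(xe^\omega)^G$ of $G$, with Jacobian $D^G(x)$. For $X\in\omega$ semisimple, $G_{xe^X}=(G_x)_X$ and $D^G(xe^X)=D^G(x)D^{G_x}(X)$. Such neighbourhoods are called *good*. A locally constant invariant function $\eta$ supported in $\omega$ will also be viewed as an invariant function on $G$ supported in $(xe^\omega)^G$.

### 1.2 Quasi-characters

Each nilpotent orbit $\mathcal O\subset\mathfrak g$ carries the self-dual measure defined by its symplectic form. The Fourier transform of this measure is a locally integrable function $\hat j(\mathcal O,\cdot)$. These functions are linearly independent near $0$ and invariant under translation by the centre of $\mathfrak g$. Let $\mathcal Q(\mathfrak g)$ be their span.

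We have $\hat j(\mathcal O,\lambda X)=|\lambda|^{-\dim\mathcal O/2}\hat j(\lambda\mathcal O,X)$ and $\lambda^2\mathcal O=\mathcal O$ for $\lambda\in F^\times$. So $\mathcal Q(\mathfrak g)$ is spanned by functions *of type* $(a,\chi)$, meaning
$$u(\lambda X)=\chi(\lambda)|\lambda|^{-a}u(X),\qquad \chi^2=1,\quad a\le\delta(G)/2.$$
Equality $a=\delta(G)/2$ corresponds to regular orbits, which exist only if $G$ is quasi-split. For a quasi-split unitary group of a hermitian space over $E$, the regular orbits are permuted transitively by $F^\times$. There is only one if the space has odd dimension.

A *quasi-character* is an invariant function $\theta$ on the regular semisimple set of $G$ such that, for each semisimple $x$, we have $\theta(xe^X)=\theta_x(X)$ on a good neighbourhood, with $\theta_x\in\mathcal Q(\mathfrak g_x)$. Let $c_\theta(x)$ be the average of the coefficients of the regular orbits in $\theta_x$, or $0$ if there are none. We use the following general facts.

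(1) Characters of representations of finite length are quasi-characters. So is the product of a quasi-character and a locally constant invariant function. Every element of $\mathcal Q(\mathfrak g_x)$ is the germ $\theta_x$ of a quasi-character ([HC], [W1, §4]).

(2) If $S$ is a maximal torus of a Borel subgroup of $G_x$, then
$$D^G(x)^{1/2}c_\theta(x)=|W(G_x,S)|^{-1}\lim_{y\to x}D^G(y)^{1/2}\theta(y),$$
where $y$ runs over the regular elements of $S$. The function $(D^G)^{1/2}c_\theta$ is locally bounded ([B2, Proposition 4.5.1]).

(3) If $\pi$ is obtained from a representation $\tau$ of a Levi subgroup $M$ by normalized induction, then
$$D^G(x)^{1/2}c_\pi(x)=\sum_yD^M(y)^{1/2}c_\tau(y),$$
where $y$ runs over the conjugacy classes of $M$ contained in the class of $x$ ([W2, 2.3], [B2, Proposition 4.7.1]).

(4) If $G$ is quasi-split, the function $u_G=\sum_{\mathcal O\text{ regular}}\hat j(\mathcal O,\cdot)$ is induced from a minimal Levi subalgebra. It therefore vanishes outside the union of the Borel subalgebras, which is closed ([B2, 3.4]).

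(5) For $\pi$ irreducible and $\mathcal O$ regular, the coefficient of $\mathcal O$ in the germ of $\theta_\pi$ at $1$ is $1$ if $\pi$ has the corresponding Whittaker model, and $0$ otherwise ([Ro], [MW], [V]).

### 1.3 The geometric multiplicity

Return to the pair $(V,W)$ of the introduction. For $t\in H$ semisimple, let $W''_t$ and $V''_t$ be the kernels of $t-1$ in $W$ and $V$. Let $W'_t$ be the orthogonal of $W_t''$ in $W$, and $R_t$ the centralizer of $t$ in $U(W'_t)$. Then
$$H_t=R_t\times U(W''_t),\qquad G_t=R_t\times U(V''_t).$$

Let $\Gamma=\Gamma(V,W)$ be the set of $H$-classes of those $t$ for which $R_t$ is a compact torus and $U(W''_t)$, $U(V''_t)$ are quasi-split. It is the disjoint union over $T\in\mathcal T$ of the sets
$$\Gamma_T=\{t\in T:R_t=T\}/W(H,T).$$
The set in braces has full measure in $T$, and $W(H,T)$ acts freely on it. Give $\Gamma_T$ the measure for which the quotient map locally preserves measures. For quasi-characters $\theta$ of $G$ and $\theta'$ of $H$, put
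$$m_{T,s}(\theta,\theta')=\int_{\Gamma_T}c_\theta\,c_{\theta'}\,(D^HD^G)^{1/2}\Delta^{s-1/2},\qquad m_{geom}(\theta,\theta')=\sum_{T\in\mathcal T}\lim_{s\to0^+}m_{T,s}(\theta,\theta').$$
The existence of the limits is part of what we shall prove.

For $t\in\Gamma$, the algebra $E[t]\subset\mathrm{End}(W'_t)$ is a product of fields $E_j=E\otimes_FF_j$. The space $W'_t$ is an orthogonal sum of one line over each $E_j$, and $R_t=\prod_j\ker N_{E_j/F_j}$. The singularities of $\Delta^{s-1/2}$ on this torus have the form $\prod_j|X_j|_{F_j}^{2s-1}$. So $m_{T,s}$ converges absolutely for $s>0$, by 1.2(2). The lines are nondegenerate and are pairwise non-isomorphic simple $E[t]$-modules. Hence:

(1) For $t\in\Gamma$, every $t$-stable totally isotropic subspace of $V$ lies in $V''_t$.

## 2. The complex of self-dual norms

In Sections 2 to 6 we assume $r=0$. After scaling the form, $(v_0,v_0)=1$. Put $d=\dim V$. Let $p_0$ be the orthogonal projector of $V$ onto $Ev_0$. The orthogonal projection of $Z\in\mathfrak g$ on $\mathfrak h$ is $Z_{\mathfrak h}=(1-p_0)Z(1-p_0)$. Since $\mathfrak g/\mathfrak h\simeq W\oplus F$, we have $D^G=D^H\Delta$ on $H$.

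### 2.1 Cells

The ultrametric norms on $W$ form the extended building of $GL_E(W)$ [BT]. The norms split by a given basis form an apartment, which the affine roots cut into facets. Any two facets lie in a common apartment, and segments do not depend on the apartment. Two norms lie in the same facet if and only if they have the same balls.

The duality $\nu^*(w)=\sup_{w'\ne0}|(w,w')|/\nu(w')$ is an involution that maps apartments affinely onto apartments. Its fixed set $\mathcal B$ is therefore convex, and it contains the midpoint of $\nu$ and $\nu^*$ for every $\nu$. A *cell* is a nonempty intersection of $\mathcal B$ with a facet. We extend norms to $V$ by $\nu(w+av_0)=\max(\nu(w),|a|)$. This extension commutes with duality.

**Lemma 2.1.1.** *(i) The cells make $\mathcal B$ a locally finite simplicial complex. In any apartment containing a cell, its barycentric coordinates are restrictions of positive multiples of affine roots.*

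*(ii) The balls of the extension of $\nu\in\mathcal B$ to $V$ depend only on the cell of $\nu$.*

*(iii) There are finitely many $H$-orbits of cells. The stabilizer $H_C$ of a cell is compact open and fixes $C$ pointwise.*

*Proof.* A facet is given by a strictly decreasing chain of lattices $(\Lambda_i)_{i\in\mathbb Z}$ with $\Lambda_{i+e}=\varpi_E\Lambda_i$. Its norms take the value $|\varpi_E|^{y_i}$ on $\Lambda_i\setminus\Lambda_{i+1}$, where $y_i<y_{i+1}$ and $y_{i+e}=y_i+1$. Put $\Lambda^\#=\{w:(w,\Lambda)\subset\mathfrak p_E\}$. The dual norm equals $|\varpi_E|^{-y_i}$ on $\Lambda_{i+1}^\#\setminus\Lambda_i^\#$. If the facet meets $\mathcal B$, there is therefore an integer $c$ with $\Lambda_{i+1}^\#=\Lambda_{c-i}$, and the cell is defined by $y_{c-i}=-y_i$.

The cell is parametrized by the gaps $g_i=y_{i+1}-y_i$, $i\in\mathbb Z/e$, subject to $g_i>0$, $\sum g_i=1$ and $g_{c-1-i}=g_i$. This is an open simplex. The gaps are affine roots, and the faces are the cells of subchains. A lattice belongs to finitely many chains. This proves (i).

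For $k\in\mathbb Z$, the sign of $2(y_i-k)=y_i-y_{c-i+2ke}$ is constant on the cell. This proves (ii).

The unit ball $\Lambda$ of a self-dual norm satisfies $\varpi_E\Lambda\subset\Lambda^\#\subset\Lambda$. The Gram matrices of such lattices form a compact set of nondegenerate hermitian matrices, in which the orbits of $GL_{d-1}(\mathcal O_E)$ are open. So these lattices form finitely many $H$-orbits. Finally, an element of $H$ preserves volumes. If it stabilizes a chain, it therefore fixes each lattice of the chain. $\blacksquare$

### 2.2 A cancellation lemma

For cells $C,C'$, let $CC'$ be the cell containing $(1-\epsilon)\nu+\epsilon\nu'$, where $\nu\in C$, $\nu'\in C'$ and $\epsilon>0$ is small. The signs of the affine roots in a common apartment show that it does not depend on $\nu,\nu'$. The cell $C$ is a face of $CC'$.

Let $f:\mathcal B\to\mathcal B$ be either the action of an element of $H$ or the constant map onto a vertex. The sequence $C_0=C$, $C_{n+1}=C_nf(C_n)$ is increasing, hence stationary. Denote its final value by $C^f$.

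**Lemma 2.2.1.** *For every cell $C'$,*
$$\sum_{C:\,C^f=C'}(-1)^{\dim C}=\begin{cases}(-1)^{\dim C'}&\text{if }f(C')=C',\\0&\text{otherwise.}\end{cases}$$

*Proof.* If $C'f(C')\ne C'$, the sum is empty and $f(C')\neq C'$. Suppose $C'f(C')=C'$, and work in an apartment containing $C'$ and $f(C')$. Segments from $C'$ to $f(C')$ begin inside $C'$, so $f(C')$ lies in the affine span of $C'$. Let $(x_i)_{i\in I}$ be the vertices of $C'$, and write
$$f(x_j)=\sum_ia_{ij}x_i,\qquad\sum_ia_{ij}=1.$$
An affine root does not take opposite signs on the closure of a cell. By Lemma 2.1.1(i), each row of $(a_{ij})$ is therefore entirely $\ge0$ or entirely $\le0$. Let $I_-$ be the set of rows having a negative entry. Draw an arrow $j\to i$ when $a_{ij}\ne0$.

Only faces of $C'$ occur in the sum. Let $C_J$ be the face with vertex set $J\neq\emptyset$. When a point of $C_J$ moves towards its image, a coordinate $i\notin J$ becomes nonzero exactly when there is an arrow from $J$ to $i$. It then has the sign of row $i$. If one of these indices lies in $I_-$, the cell $C_Jf(C_J)$ is not a face of $C'$. Otherwise it is obtained by adjoining these indices to $J$. Hence $C_J^f=C'$ if and only if

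(1) $J$ contains $I_-$, and every index can be reached from $J$ by following arrows.

Suppose there is some $j\in I_-$, so that $f(C')\ne C'$. Choose $i$ with $a_{ij}>0$. Then $i\notin I_-$, and adding $i$ to $J$ or removing it does not affect (1). The sum is zero.

If $I_-$ is empty, $f(C')$ is a face of $C'$. If $f(C')=C'$, the matrix is the identity and (1) forces $J=I$. Otherwise $f$ is constant, with value a vertex $x_i$ of $C'\ne\{x_i\}$. The solutions of (1) are then $I$ and $I\setminus\{i\}$, and they cancel. $\blacksquare$

### 2.3 Lattices and congruence subgroups

Let $L_C$ be the lattice of those $Z\in\mathfrak g$ whose operator norm $\|Z\|_\nu$ on $V$ is at most $1$ for $\nu\in C$. It is well defined by Lemma 2.1.1(ii). In an apartment, the condition $\|Z\|_\nu\le1$ is a system of weak affine inequalities on $\nu$. Therefore
$$L_C\cap L_{C'}\subset L_{CC'}\subset L_C.\tag{1}$$
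For $h\in H$ and $Z\in\mathfrak g$, let $\mathcal B(h,Z)$ be the union of the cells $C$ with $h\in H_C$ and $Z\in L_C$.

(2) The set $\mathcal B(h,Z)$ is a convex subcomplex. It is nonempty if $h$, $Z$ and $p_0$ preserve a common $\mathcal O_E$-lattice of $V$.

The first assertion follows from the same inequalities. For the second, scale the lattice to the form $\Lambda\oplus\mathcal O_Ev_0$. The gauge norm $\nu$ of $\Lambda$ is fixed by $h$ and satisfies $\|Z\|_\nu\le1$. The same holds for $\nu^*$, because $h$ is unitary and $Z$ is skew-adjoint. So it holds for their midpoint.

Let $\mathfrak k_C$ be the lattice dual to $L_C$ for $\psi(\langle\,,\rangle)$. Like $L_C$, it is stable under $Z\mapsto Z_{\mathfrak h}$. For $N$ large, define compact open subgroups of $G$ and $H$ by
$$K_{C,N}=\exp(\varpi^N\mathfrak k_C),\qquad K'_{C,N}=\exp\big(\varpi^N(\mathfrak k_C\cap\mathfrak h)\big)\subset K_{C,N}\cap H_C.$$

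**Lemma 2.3.1.** *For $N$ large and all cells $C,C'$, we have $K_{CC',N}=K_{C,N}\,(K_{CC',N}\cap K_{C',N})$. The same holds for the groups $K'$.*

*Proof.* Dualizing (1) gives $\mathfrak k_C\subset\mathfrak k_{CC'}\subset\mathfrak k_C+\mathfrak k_{C'}$. Hence $\mathfrak k_{CC'}=\mathfrak k_C+(\mathfrak k_{CC'}\cap\mathfrak k_{C'})$. By the Campbell–Hausdorff formula, $\exp(\varpi^N\mathfrak k_C+Y)=K_{C,N}\exp Y$ for $Y\in\varpi^N\mathfrak k_{CC'}$ and $N$ large. The bound on $N$ is uniform, since pairs formed by a cell and one of its faces fall into finitely many $H$-orbits. For $K'$, project the inclusions to $\mathfrak h$. $\blacksquare$

## 3. Statement of the problem

Fix representatives of the $H$-orbits of cells, and put
$$\Phi(h,Z)=\sum_{C\in H\backslash\mathcal B}\frac{(-1)^{\dim C}}{\mathrm{vol}(H_C)}\mathbf 1_{H_C}(h)\mathbf 1_{L_C}(Z).$$
For functions of two variables, a hat denotes the Fourier transform in the second variable, normalized by $\Phi(h,Z)=\int\hat\Phi(h,Y)\psi(\langle Y,Z\rangle)\,dY$. For quasi-characters $\theta$ of $G$ and $\theta'$ of $H$, and $N$ large, define
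$$J_N(\theta,\theta')=\int_H\int_{\mathfrak g}\theta'(h)\,\theta\big(h\exp(\varpi^NY)\big)\,\hat\Phi(h,Y)\,dY\,dh.$$
Equivalently,
$$J_N(\theta,\theta')=\sum_{C\in H\backslash\mathcal B}\frac{(-1)^{\dim C}}{\mathrm{vol}(H_C)\,\mathrm{vol}(K_{C,N})}\int_{H_C}\int_{K_{C,N}}\theta'(h)\theta(hk)\,dk\,dh.\tag{1}$$
These integrals converge absolutely, because quasi-characters are locally integrable.

**Theorem 3.0.1** (geometric expansion). *For all quasi-characters $\theta,\theta'$, each $m_{T,s}(\theta,\theta')$ has a limit as $s\to0^+$, and $J_N(\theta,\theta')=m_{geom}(\theta,\theta')$ for $N$ large.*

**Theorem 3.0.2** (spectral expansion). *If $\pi$ and $\sigma$ are tempered, then $J_N(\theta_\pi,\theta_{\sigma^\vee})$ tends to $m(\pi,\sigma)$ in $\mathbb N\cup\{\infty\}$.*

## 4. Use of the Fourier transform

In Sections 4 and 5 we fix an integral semisimple element $x\in H$. Write $G_x=R\times G''$ and $H_x=R\times H''$ as in 1.3. Let $\mathfrak z$ be the centre of the Lie algebra $\mathfrak r$ of $R$. Let $A$ be a discrete, cocompact, free abelian subgroup of the centre of $R$, with the counting measure. Thus $A=1$ exactly when this centre is compact.

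For $\varphi\in C_c^\infty(\mathfrak h_x\times\mathfrak g_x)$, $u\in\mathcal Q(\mathfrak g_x)$ and $u'\in\mathcal Q(\mathfrak h_x)$, put
$$O\varphi(X,Z)=\int_{H_x/A}\varphi(y\cdot X,y\cdot Z)\,dy,$$
$$I_N(u,u',\varphi)=\int_{\mathfrak h_x}\int_{\mathfrak g_x}u'(X)\,u(X+\varpi^NY)\,\hat\varphi(X,Y)\,dY\,dX.$$

### 4.1 Two vanishing lemmas

**Lemma 4.1.1.** *The integral $O\varphi$ converges absolutely almost everywhere. If it vanishes almost everywhere, then $I_N(u,u',\varphi)=0$ for all $N$.*

*Proof.* Fix $X\in\mathfrak h_x$ regular semisimple, with centralizer $S$ in $H_x$. Its orbit is closed, so $\varphi(y\cdot X,\cdot)$ vanishes for $y$ outside a set that is compact modulo $S$. For $f\in C_c^\infty(\mathfrak g_x)$, there is thus a lattice $L\subset\mathfrak g_x$ with
$$\int_{H_x/A}\int_{\mathfrak g_x}|\varphi(y\cdot X,y\cdot Z)f(Z)|\,dZ\,dy\ll\int_{S/A}\mathrm{vol}(L\cap s\cdot L)\,ds.$$
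On the split part of $S$, the last integrand is $\ll\prod_\alpha\min(1,|\alpha(s)|)$, where $\alpha$ runs over the weights in $\mathfrak g_x$. These weights include the roots of $H_x$, so the integral is finite. This proves the first assertion.

It also allows us to apply Parseval's identity under the integral over $y$:
$$\int O\varphi(X,Z)\overline{f(Z)}\,dZ=\int O\hat\varphi(X,Y)\overline{\hat f(Y)}\,dY.$$
So if $O\varphi=0$ almost everywhere, then $O\hat\varphi=0$ almost everywhere. Let $\rho_0$ be the characteristic function of the support of $\hat\varphi$. Put $\rho=\rho_0/O\rho_0$ on that support and $\rho=0$ elsewhere. Then $O\rho=1$ almost everywhere on the support. The function $\Theta(X,Y)=u'(X)u(X+\varpi^NY)$ is locally integrable and $H_x$-invariant. By Fubini's theorem,
$$\int\Theta\,\hat\varphi=\int\Theta\,\hat\varphi\,O\rho=\int\Theta\,\rho\,O\hat\varphi=0.\qquad\blacksquare$$

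Let $\mathcal N$ be the set of $(X,Z)\in\mathfrak h_x\times\mathfrak g_x$ such that $Z$ and $Z_{\mathfrak h}$ are nilpotent and $[X,Z]=0$.

**Lemma 4.1.2.** *If $\varphi$ vanishes on $\mathcal N$, then $I_N(u,u',\varphi)=0$ for $N$ large.*

*Proof.* The function $u$ is the Fourier transform of an invariant measure $\mu$ on the nilpotent cone. So $I_N=\int u'f_N$, where
$$f_N(X)=\int\psi(\langle X,Z\rangle)\,\varphi(X,\varpi^NZ)\,d\mu(Z).\tag{1}$$
By compactness, we may assume that $\varphi$ is the characteristic function of a product $B\times B'$ of compact open sets satisfying one of the following conditions.

(a) $B'$ contains no nilpotent element. Then $f_N=0$.

(b) The projection $B'_{\mathfrak h}$ contains no nilpotent element. The Fourier transform of $f_N$ is supported in $\pm\varpi^{-N}B'_{\mathfrak h}+L$, for a lattice $L$ independent of $N$. For $N$ large this set misses the nilpotent cone, so $\int u'f_N=0$.

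(c) For some $Y\in\mathfrak g_x$, the function $\psi(\langle X,[Y,Z]\rangle)$ is a constant $\zeta\ne1$ on $B\times B'$. For $N$ large, conjugation by $\exp(\varpi^NY)$ preserves $\varpi^{-N}B'$. On this set it sends $Z$ to $Z+[Y,\varpi^NZ]$, up to an error tending uniformly to $0$. This substitution in (1) gives $f_N=\zeta f_N$, so $f_N=0$. $\blacksquare$

### 4.2 Change of cutoff function

For $k\ge0$, let $\Omega_k$ be the set of $(X,Z)\in\mathfrak h_x\times\mathfrak g_x$ such that $X$, $\varpi^{-k}Z$ and $p_0$ preserve a common $\mathcal O_E$-lattice of $V$. These sets are $H_x$-invariant and decrease with $k$.

**Lemma 4.2.1.** *(i) The set $\Omega_k$ is open and closed.*

*(ii) It contains every $(X,Z)\in\mathcal N$ with $X$ integral.*

*(iii) Let $\lambda\in\mathcal O_F\setminus\{0\}$, and let $z\in\mathfrak z$ and $X\in\mathfrak h_x$ be integral. If $(z+\lambda X,Z)\in\Omega_{k+d\,\mathrm{val}(\lambda)}$, then $(X,Z)\in\Omega_k$.*

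*Proof.* Let $\mathcal A$ be the $\mathcal O_E$-algebra generated by $X$, $Z_1=\varpi^{-k}Z$ and $p_0$.

(i) Openness is clear. At a point of the closure, every element of $\mathcal A$ has trace in $\mathcal O_E$. Choose a composition series of $V$ under $E\mathcal A$. The image of $E\mathcal A$ in $\mathrm{End}(\mathrm{gr}\,V)$ is semisimple, so the trace form is nondegenerate on it. The image of $\mathcal A$ is therefore bounded, and each graded piece has a stable lattice. Split the filtration. After these lattices are suitably rescaled, the three generators preserve their direct sum.

(ii) By Cramer's rule, $((1-sZ)^{-1}v_0,v_0)=\det(1-sZ_{\mathfrak h})/\det(1-sZ)=1$. Hence $p_0Z^ip_0=0$ for $i\ge1$. Also, $X$ commutes with $Z$ and $p_0$. So $\mathcal A$ is spanned by the elements $X^aZ_1^b$ and $X^aZ_1^bp_0Z_1^c$ with $a,b,c<d$. It is bounded, and hence preserves a lattice.

(iii) Let $\Lambda$ be stable under $z+\lambda X$, $\lambda^{-d}Z_1$ and $p_0$. Since $z$ is integral and commutes with these operators, we may enlarge $\Lambda$ so that it is also stable under $z$. Then $\Lambda'=\sum_{i<d}X^i\Lambda$ is stable under $X$ and $p_0$, and $\Lambda\subset\Lambda'\subset\lambda^{-d}\Lambda$. So $Z_1\Lambda'\subset\Lambda\subset\Lambda'$. $\blacksquare$

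Let $\eta$ be a locally constant invariant function on $\mathfrak h_x$, supported on integral elements. We call $\varphi\in C_c^\infty(\mathfrak h_x\times\mathfrak g_x)$ a *cutoff for $\eta$* if $\varphi(X,Z)=0$ whenever $X$ is not integral, and if $O\varphi(X,Z)=\eta(X)$ almost everywhere on some $\Omega_k$. For $z,\lambda$ as in (iii), define $\eta_{z,\lambda}$ by $\eta_{z,\lambda}(z+\lambda X)=\eta(X)$.

**Proposition 4.2.2.** *Let $\varphi$ be a cutoff for $\eta$. For $N$ large, $I_N(u,u',\varphi)$ takes a value $I(u,u',\eta)$ that depends neither on $N$ nor on $\varphi$. The function $\eta_{z,\lambda}$ also has a cutoff. If $u,u'$ have types $(a,\chi),(a',\chi')$, then*
$$I(u,u',\eta_{z,\lambda})=\chi\chi'(\lambda)\,|\lambda|^{\dim H_x-a-a'}\,I(u,u',\eta).$$

*Proof.* Let $\varphi_1$ be the difference of two cutoffs. For $k$ large, Lemma 4.1.1 applies to $\varphi_1\mathbf 1_{\Omega_k}$. By Lemma 4.2.1(ii), Lemma 4.1.2 applies to $\varphi_1(1-\mathbf 1_{\Omega_k})$. So $I_N(u,u',\varphi_1)=0$ for $N$ large. By 4.1(1), increasing $N$ by $1$ amounts to replacing $\varphi$ by the cutoff $\varphi(X,\varpi Z)$. This proves the first assertion.

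Define $\varphi'(z+\lambda X,Z)=\varphi(X,\lambda Z)$. By Lemma 4.2.1(iii), this is a cutoff for $\eta_{z,\lambda}$. The substitution $(X,Y)\mapsto(z+\lambda X,\lambda Y)$ in $I_N(u,u',\varphi')$ gives the formula. $\blacksquare$

## 5. Descent to the Lie algebra

Fix quasi-characters $\theta,\theta'$ and a good neighbourhood $\omega\subset\mathfrak h_x$, small enough in terms of them. In this section $\eta$ is a locally constant invariant function supported in $\omega$.

### 5.1 Localization of $J_N$

**Proposition 5.1.1.** *If $A\ne1$, then $J_N(\theta,\eta\theta')=0$ for $N$ large. If $A=1$, then $\eta$ has a cutoff, and for $N$ large*
$$J_N(\theta,\eta\theta')=D^H(x)\,I(\theta_x,\theta'_x,\eta).$$

*Proof.* Choose $\lambda\in\mathcal O_F\setminus\{0\}$ such that the power series $e^{\lambda T}$ and $\lambda T/(e^{\lambda T}-1)$ have integral coefficients tending to $0$. We take $\omega$ so small that $\lambda^{-1}X$ is integral for $X\in\omega$. We also require $\omega$ to lie in good neighbourhoods where the expansions of $\theta$ and $\theta'$ hold.

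The $y\in H$ for which $y\cdot xe^\omega$ meets one of the finitely many groups $H_C$ occurring in $\Phi$ form a set that is compact modulo $H_x$. Choose $\alpha\ge0$ in $C_c^\infty(H)$ with $\int_{H_x}\alpha(yy')\,dy'=1$ on this set. Define $\varphi_0\in C_c^\infty(\mathfrak h_x\times\mathfrak g)$ by
$$\varphi_0(X,Z)=\eta(X)\int_H\alpha(y)\,\Phi(y\cdot xe^X,y\cdot Z)\,dy.$$
Integration over $H\times^{H_x}\omega$ gives
$$J_N(\theta,\eta\theta')=D^H(x)\int_\omega\int_{\mathfrak g}\theta'_x(X)\,\theta\big(xe^X\exp(\varpi^NY)\big)\,\hat\varphi_0(X,Y)\,dY\,dX.\tag{1}$$

Let $Y\mapsto Y_x$ be the orthogonal projection of $\mathfrak g$ on $\mathfrak g_x$, and put $j_X=\mathrm{ad}X/(1-e^{-\mathrm{ad}X})$. Consider the map
$$\mathfrak g_x^\perp\times\mathfrak g_x\to G,\qquad(Y_1,Y_2)\mapsto e^{Y_1}\cdot xe^{X+Y_2}.$$
After left translation to $1$, its differential at $0$ is $(\mathrm{Ad}(xe^X)^{-1}-1)Y_1+j_X^{-1}Y_2$, which is invertible. By the inverse function theorem, for $Y$ small the element $xe^Xe^Y$ is conjugate to $x\exp(X+j_X\gamma_X(Y)_x)$. Here $\gamma_X(Y)\in\mathfrak g$ is analytic in $(X,Y)$ and equals $Y$ up to terms of order at least two in $Y$.

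Let $X$ range over a compact set and $Y$ over a lattice, chosen to contain the support of $\hat\varphi_0$. For $N$ large, $Y\mapsto\varpi^{-N}\gamma_X(\varpi^NY)$ is a measure-preserving bijection of this lattice. It is so close to the identity that it leaves $\hat\varphi_0$ unchanged. We may therefore replace the factor $\theta(\cdots)$ in (1) by $\theta_x(X+\varpi^Nj_XY_x)$. Taking the image of the measure $\hat\varphi_0(X,Y)dY$ under $Y\mapsto j_XY_x$, we obtain
$$J_N(\theta,\eta\theta')=D^H(x)\,I_N(\theta_x,\theta'_x,\varphi),\qquad\varphi(X,Z)=\varphi_0(X,j_X^*Z)\quad(Z\in\mathfrak g_x),$$
where $j_X^*=\mathrm{ad}X/(e^{\mathrm{ad}X}-1)$ is the transpose of $j_X$.

It remains to compute $O\varphi$. Put $h=xe^X$ and $Z_1=j_X^*Z$. The group $A$ acts freely on the cells, since stabilizers are compact. Unfolding the definition of $\Phi$ gives
$$O\varphi(X,Z)=\eta(X)\int_{H/A}\Phi(y\cdot h,y\cdot Z_1)\,dy=\eta(X)\sum_{C\in A\backslash\mathcal B(h,Z_1)}(-1)^{\dim C}.$$
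The same computation without signs, together with Lemma 4.1.1, shows that the last sum is finite for almost all $(X,Z)$. By 2.3(2), $A\backslash\mathcal B(h,Z_1)$ is empty or has the homotopy type of a torus of dimension $\mathrm{rank}\,A$. If $A\ne1$, its Euler characteristic is zero, and Lemma 4.1.1 concludes.

If $A=1$, the sum is $1$ whenever $\mathcal B(h,Z_1)$ is nonempty. Let $X\in\omega$ and $(X,Z)\in\Omega_{d\,\mathrm{val}(\lambda)}$. By Lemma 4.2.1(iii), some lattice is stable under $\lambda^{-1}X$, $Z$ and $p_0$. Since $x$ is integral and commutes with these operators, we may take the lattice stable under $x$ too. By the choice of $\lambda$, it is then stable under $h$ and $Z_1$. So $\mathcal B(h,Z_1)\ne\emptyset$ by 2.3(2), and $\varphi$ is a cutoff for $\eta$. $\blacksquare$

### 5.2 Localization of $m_{T,s}$

**Lemma 5.2.1.** *If $A\ne1$, then $m_{T,s}(\theta,\eta\theta')=0$. Suppose that $\theta_x,\theta'_x$ have types $(a,\chi),(a',\chi')$ and that $\eta_{z,\lambda}$ is also supported in $\omega$. Then, with $k=\dim T-\dim W'_x$,*
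$$m_{T,s}(\theta,\eta_{z,\lambda}\theta')=\chi\chi'(\lambda)\,|\lambda|^{\dim H_x-a-a'+2ks}\,m_{T,s}(\theta,\eta\theta').$$

*Proof.* The $H$-classes in $(xe^\omega)^H$ correspond to the $H_x$-classes in $\omega$. For $t=xe^X$ semisimple, $R_t$ contains the centre of $R$. This gives the first assertion.

The substitution $X\mapsto z+\lambda X$ changes neither $W''_t$ nor $R_t$, so it preserves membership in $\Gamma_T$. The integrand is $c_\theta c_{\theta'}D^H\Delta^s\,dt$. The substitution multiplies its five factors respectively by
$$\chi(\lambda)|\lambda|^{\delta(G_t)/2-a},\quad\chi'(\lambda)|\lambda|^{\delta(H_t)/2-a'},\quad|\lambda|^{\dim H_x-\dim H_t},\quad|\lambda|^{2ks},\quad|\lambda|^{\dim T}.$$
For the first two, use $\theta_t(Y)=\theta_x(X+Y)$ for small $Y\in\mathfrak g_t$, its analogue for $\theta'$, and the homogeneity of $\hat j$. Finally, $\delta(G_t)+\delta(H_t)=2\dim U(W''_t)=2(\dim H_t-\dim T)$. $\blacksquare$

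## 6. The geometric expansion up to a constant

**Proposition 6.0.1.** *Suppose that $W\ne0$ and that Theorem 3.0.1 holds for all pairs of smaller dimension. Then the limits defining $m_{geom}(\theta,\theta')$ exist for all quasi-characters $\theta,\theta'$. Moreover, there is a constant $\beta$, independent of $\theta,\theta'$, such that for $N$ large*
$$J_N(\theta,\theta')=m_{geom}(\theta,\theta')+\beta\,c_\theta(1)c_{\theta'}(1).$$

*Proof.* Call a pair $(\theta,\theta')$ *correct* if it satisfies the conclusion of Theorem 3.0.1. For $x\in H$ integral and semisimple, consider the following property.

$(P_x)$ For all $\theta,\theta'$, there is a good neighbourhood $\omega\subset\mathfrak h_x$ such that $(\theta,\eta\theta')$ is correct for every $\eta$ supported in $\omega$.

We first observe:

(1) If $(P_x)$ holds at every integral semisimple $x$ in the support of $\theta'$, then $(\theta,\theta')$ is correct.

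Indeed, $J_N$ and $m_{T,s}$ involve $\theta'$ only near the union of the representatives $H_C$ and of the tori $T\in\mathcal T$. This is a compact set of integral elements. Each of its elements lies in every set $(xe^\omega)^H$ attached to its semisimple part $x$. Take a finite subcover, and refine it to a partition into invariant open and closed sets.

We prove $(P_x)$ for $x\ne1$ by induction on $\dim G_x$, and then run the same argument at $x=1$. If $A\ne1$, everything vanishes by Section 5. Suppose $A=1$. For $\omega$ small, our expressions depend only on $\theta_x,\theta'_x$ and $\eta$. By bilinearity and 1.2(1), we may assume that the germs are nonzero, of types $(a,\chi)$ and $(a',\chi')$.

Write $\mathfrak h_x=\mathfrak z\oplus\mathfrak h_1$, with $\mathfrak h_1=[\mathfrak r,\mathfrak r]\oplus\mathfrak h''$. Take $\omega=\omega_0\times\omega_1$, where $\omega_0$ is a lattice and $\omega_1$ is stable under multiplication by $\mathcal O_F$. An element of $\mathfrak h_x\setminus\mathfrak z$ is not central in $\mathfrak g_x$. By (1) and the induction hypothesis, $(\theta,\eta\theta')$ is therefore correct whenever $\eta$ vanishes on $\mathfrak z$. So it suffices to treat the characteristic function $\eta$ of $(z+L)\times\omega_1$, where $z\in\omega_0$ and $L\subset\omega_0$ is a lattice.

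Let $\lambda\in\mathcal O_F\setminus\{0\}$, and let $\eta'$ be the characteristic function of $(z+L)\times(\omega_1\setminus\lambda\omega_1)$. It vanishes on $\mathfrak z$. The difference $\eta-\eta'$ is a sum of $|\lambda|^{-\dim\mathfrak z}$ functions $\eta_{z',\lambda}$ with $z'\in\omega_0$. Put $\kappa=\dim H_x-\dim\mathfrak z-a-a'$. Propositions 4.2.2 and 5.1.1 and Lemma 5.2.1 give, for $N$ large,
$$\big(1-\chi\chi'(\lambda)|\lambda|^{\kappa}\big)\,J_N(\theta,\eta\theta')=J_N(\theta,\eta'\theta'),$$
$$\big(1-\chi\chi'(\lambda)|\lambda|^{\kappa+2ks}\big)\,m_{T,s}(\theta,\eta\theta')=m_{T,s}(\theta,\eta'\theta').$$
Unless $\kappa=0$ and $\chi\chi'=1$, we can choose $\lambda$ with $\chi\chi'(\lambda)|\lambda|^\kappa\ne1$. Since $(\theta,\eta'\theta')$ is correct, so is $(\theta,\eta\theta')$. This includes the existence of each limit in $s$.

Suppose now that $\kappa=0$ and $\chi\chi'=1$. We have $a+a'\le\delta(R)+\dim H''$, so $\kappa\ge\mathrm{rank}\,R-\dim\mathfrak z$. Hence $R$ is a compact torus, $G''$ and $H''$ are quasi-split, and both germs involve only regular orbits. One of $V''_x,W''_x$ has odd dimension, so one of $\chi,\chi'$ is trivial, and then both are. Up to scalars, $\theta_x=u_{G''}$ and $\theta'_x=u_{H''}$. We claim:

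(2) At a point $t=xe^X$ of $\Gamma$ with $X\in\omega$, the product $c_\theta(t)c_{\theta'}(t)$ is $1$ if $X\in\mathfrak z$, and $0$ otherwise.

The first case is clear. In the second, the component $X''\in\mathfrak h''$ of $X$ is nonzero. Consider whichever of $V''_x,W''_x$ has even dimension. If $X''$ lay in a Borel subalgebra for this space, it would stabilize a totally isotropic subspace of half the dimension. By 1.3(1), this subspace would lie in the kernel of $X''$. That is impossible, as the kernel is a proper nondegenerate subspace. Now 1.2(4) gives (2).

By (2), $m_{T,s}(\theta,\eta\theta')$ vanishes unless $T$ is conjugate to $R$, in which case it equals
$$D^H(x)\Delta(x)^s\,\mathrm{vol}(L)/\mathrm{vol}(R).\tag{3}$$
To compute $J_N$, let $\varphi''$ be a cutoff for $\mathbf 1_{\omega_1}$ relative to the pair $(V''_x,W''_x)$ and the element $1$. Let $L'$ be the lattice of integral elements of $\mathfrak z$. Then
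$$\mathrm{vol}(R)^{-1}\,\mathbf 1_{z+L}(X')\,\mathbf 1_{L'}(Z')\,\varphi''(X'',Z'')$$
is a cutoff for $\eta$, where $X',Z'$ denote the components in $\mathfrak z$. So, for $N$ large,
$$J_N(\theta,\eta\theta')=D^H(x)\,I(u_{G''},u_{H''},\mathbf 1_{\omega_1})\,\mathrm{vol}(L)/\mathrm{vol}(R).\tag{4}$$
If $x\ne1$, Theorem 3.0.1 holds for $(V''_x,W''_x)$. Formulas (3) and (4) for that pair, at the element $1$, show that $I(u_{G''},u_{H''},\mathbf 1_{\omega_1})=1$ for $\omega_1$ small. Thus (4) is the limit of (3), and $(P_x)$ is proved.

At $x=1$, the same argument proves $(P_1)$ if $G$ or $H$ is not quasi-split, and we take $\beta=0$. Otherwise fix quasi-characters $\theta_0,\theta'_0$ with germs $u_G,u_H$ at $1$. By (1), (3) and (4), $m_{geom}(\theta_0,\theta'_0)$ exists and $J_N(\theta_0,\theta'_0)$ is eventually constant. Let $\beta$ be this constant minus $m_{geom}(\theta_0,\theta'_0)$.

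For arbitrary $\theta$, the component of type $(\delta(G)/2,1)$ of its germ at $1$ is $c_\theta(1)u_G$, and similarly for $\theta'$. We have shown that all other pairs of types are correct near $1$. By (1), the tensor $\theta\otimes\theta'-c_\theta(1)c_{\theta'}(1)\,\theta_0\otimes\theta'_0$ is therefore a sum of correct pairs. $\blacksquare$

## 7. Induction and multiplicities

In this section $r$ is arbitrary. Put
$$n(\pi,\rho)=m(\pi,\rho^\vee)=\dim\mathrm{Hom}_{HU}(\pi\otimes\rho,\xi).$$
Let $V^+=V\oplus Ev'_0$, with $(v'_0,v'_0)=-(v_0,v_0)$. The pair $(V^+,V)$ has codimension one. Since $V^+=W\oplus\mathbb H^{r+1}$, the group $G^+=U(V^+)$ has a Levi subgroup $M=GL_{r+1}(E)\times H$.

We use the following result of Gan, Gross and Prasad [GGP, Theorem 15.1].

(1) Let $\pi$ and $\rho$ be irreducible representations of $G$ and $H$, and let $\tau$ be an irreducible supercuspidal representation of $GL_{r+1}(E)$. Suppose that $\pi^\vee$ lies in no Bernstein component with cuspidal datum of the form $(GL_{r+1}(E)\times M',\tau\otimes\mu)$. Then
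$$\mathrm{Hom}_G\big(i_M^{G^+}(\tau\otimes\rho)\otimes\pi,\mathbb C\big)\simeq\mathrm{Hom}_{HU}(\pi\otimes\rho,\xi).$$

This is Mackey theory for the at most two $G$-orbits of totally isotropic subspaces of dimension $r+1$ in $V^+$. The hypothesis removes the closed orbit. The open orbit gives the right side, by the Gelfand–Kazhdan description of $\tau$ on the mirabolic subgroup.

**Proposition 7.0.1.** *Let $\pi$ and $\rho$ be tempered. There is a tempered representation $\pi^+$ of $G^+$ such that:*

*(i) $n(\pi^+,\pi)=n(\pi,\rho)$ and $c_{\pi^+}(1)=c_\rho(1)$;*

*(ii) the set $\mathcal T$ for $(V,W)$ embeds in that for $(V^+,V)$, and $m_{T,s}(\theta_{\pi^+},\theta_\pi)$ equals $m_{T,s}(\theta_\pi,\theta_\rho)$ for $T$ in the image and $0$ otherwise.*

*Proof.* There are infinitely many inertial classes of supercuspidal representations of $GL_{r+1}(E)$. Choose $\tau$ unitary and satisfying the hypothesis of (1) for every irreducible summand of $\pi$. Put $\pi^+=i_M^{G^+}(\tau\otimes\rho)$. Since $\tau$ is generic, $c_\tau(1)=1$ by 1.2(5). So (i) follows from (1) and 1.2(3).

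Let $t\in\Gamma(V^+,V)$, and suppose that $y\in M$ is conjugate to $t$ in $G^+$. By 1.3(1), its component in $GL_{r+1}(E)$ is trivial, so $y\in H$. By Witt's theorem, $y$ is unique up to conjugacy in $H$, and it is conjugate to $t$ in $G$. The fixed space of $y$ in $V^+$ is $W''_y\oplus\mathbb H^{r+1}$. So the classes $y$ that occur are exactly those of $\Gamma(V,W)$. This identifies $\Gamma(V,W)$ with a subset of $\Gamma(V^+,V)$, with the same tori, measures and function $\Delta$. By 1.2(3), the function $(D^{G^+})^{1/2}c_{\pi^+}$ equals $(D^H)^{1/2}c_\rho$ on this subset and vanishes outside it. $\blacksquare$

## 8. The spectral expansion

We return to $r=0$ and prove Theorem 3.0.2. Put $\Pi=\pi\otimes\sigma^\vee$. This is an admissible representation of $G\times H$, in which we embed $H$ diagonally. Let $\mathcal V=\mathrm{Hom}_H(\Pi,\mathbb C)$, so that $m(\pi,\sigma)=\dim\mathcal V$.

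### 8.1 A projector

(1) The matrix coefficients of $\Pi$ are absolutely integrable over $H$.

Use the Cartan decomposition of $H$. Let $a$ be a dominant element, acting on a maximal hyperbolic system of $W$ by scalars $a_i^{\pm1}$, with $a_i\in\varpi^{\mathbb N}$. Let $\delta_H,\delta_G$ be the moduli of compatible minimal parabolic subgroups. Then $\delta_G(a)=\delta_H(a)\prod_i|a_i|^2$. The double coset of $a$ has volume $\ll\delta_H(a)^{-1}$. By temperedness and [W3, Lemme II.1.1], a coefficient of $\Pi$ is bounded there by $\delta_G(a)^{1/2}\delta_H(a)^{1/2}$ times a polynomial in the $\mathrm{val}(a_i)$. The remaining factor $\prod_i|a_i|$ makes the sum converge.

Fix $N$ large. Let $e_C$ be the projector of $\Pi$ onto the vectors fixed by $K_{C,N}\times K'_{C,N}$. It has finite rank. By equivariance and Lemma 2.3.1,
$$\Pi(h)e_C=e_{hC}\Pi(h),\qquad e_Ce_{CC'}=e_{CC'},\qquad e_{CC'}e_{C'}=e_Ce_{C'}.\tag{2}$$
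For $\ell\in\mathcal V$ and $v\in\Pi$, define, by a sum over all cells,
$$P\ell(v)=\sum_C(-1)^{\dim C}\ell(e_Cv)=\sum_{C\in H\backslash\mathcal B}\frac{(-1)^{\dim C}}{\mathrm{vol}(H_C)}\int_H\ell\big(e_C\Pi(h)v\big)\,dh.\tag{3}$$
The linear form $\ell\circ e_C$ is smooth, so the integrands are matrix coefficients. By (1), both expressions converge absolutely. Thus $P$ is an endomorphism of $\mathcal V$ of finite rank.

**Lemma 8.1.1.** *The endomorphism $P$ is a projector, and its trace tends to $\dim\mathcal V$ as $N\to\infty$.*

*Proof.* Let $y$ be a vertex, $f$ the constant map onto $y$, and $v\in e_y\Pi$. By (2), $e_Cv=e_{Cy}v$, and hence $e_Cv=e_{C^f}v$. Group the terms of (3) according to $C^f$. Lemma 2.2.1 gives $P\ell(v)=\ell(v)$.

So $P\ell$ agrees with $\ell$ on $\Pi_N=\sum_ye_y\Pi$. This space contains every $e_C\Pi$, so $P\ell$ depends only on the restriction of $\ell$ to $\Pi_N$. Hence $P^2=P$, and the rank of $P$ is the dimension of the space of these restrictions. The spaces $\Pi_N$ increase and exhaust $\Pi$. $\blacksquare$

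### 8.2 Computation of the trace

**Lemma 8.2.1.** *We have $\mathrm{tr}\,P=J_N(\theta_\pi,\theta_{\sigma^\vee})$.*

*Proof.* Put $\Theta(h,C)=\mathrm{tr}(\Pi(h)e_C)$, an integrable function of $h\in H$. The term indexed by $C$ on the right of 8.1(3) factors through the finite-dimensional space $(e_C\Pi)^*$. Computing its trace on that space gives
$$\mathrm{tr}\,P=\sum_{C\in H\backslash\mathcal B}\frac{(-1)^{\dim C}}{\mathrm{vol}(H_C)}\int_H\Theta(h,C)\,dh.\tag{1}$$
Let $C_1=C\,h(C)$. By 8.1(2),
$$e_C\Pi(h)e_C=e_Ce_{hC}\Pi(h)=e_{C_1}e_{hC}\Pi(h)=e_{C_1}\Pi(h)e_C.$$
Taking traces and using $e_Ce_{C_1}=e_{C_1}$ gives $\Theta(h,C)=\Theta(h,C_1)$. By iteration, $\Theta(h,C)=\Theta(h,C^h)$.

For a face $C$ of a cell $C'$, put
$$b(C,C')=(-1)^{\dim C}\int_{\{h\,:\,C^h=C'\}}\Theta(h,C')\,dh.$$
This function of pairs is $H$-invariant, and (1) becomes
$$\mathrm{tr}\,P=\sum_{C\in H\backslash\mathcal B}\frac1{\mathrm{vol}(H_C)}\sum_{C'}b(C,C')=\sum_{C'\in H\backslash\mathcal B}\frac1{\mathrm{vol}(H_{C'})}\sum_{C}b(C,C').$$
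Indeed, both finite sums equal the sum of $b(C,C')/\mathrm{vol}(H_C\cap H_{C'})$ over the $H$-orbits of pairs. By Lemma 2.2.1,
$$\sum_Cb(C,C')=(-1)^{\dim C'}\int_{H_{C'}}\Theta(h,C')\,dh.$$
Now $\Theta(h,C')$ is the average of $\theta_\pi(hk)\theta_{\sigma^\vee}(hk')$ over $k\in K_{C',N}$ and $k'\in K'_{C',N}$. Since $K'_{C',N}\subset K_{C',N}\cap H_{C'}$, the variable $k'$ can be absorbed into $h$ and $k$. We obtain formula 3(1). $\blacksquare$

Lemmas 8.1.1 and 8.2.1 prove Theorem 3.0.2.

## 9. A formula for the multiplicity

### 9.1 Proof of Theorem 3.0.1

We argue by induction on $\dim W$. If $W=0$, the complex $\mathcal B$ is a point and both sides equal $\theta(1)\theta'(1)$. If $W\ne0$, Proposition 6.0.1 applies. It remains to show that $\beta=0$ when $G$ and $H$ are quasi-split.

In that case $V$ is isotropic. So $W=W_0\oplus Ew_0$ with $(w_0,w_0)=-1$, and $V=W_0\oplus\mathbb H$. In particular $U(W_0)$ is quasi-split. Let $\rho$ and $\rho_0$ be unitary principal series of $H$ and $U(W_0)$. By 1.2(3), $c_\rho(1)=c_{\rho_0}(1)=1$.

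Apply Proposition 7.0.1 to the pair $(W,W_0)$, for which $W^+=V$. It provides a tempered representation $\rho^+$ of $G$ with $c_{\rho^+}(1)=1$ and
$$n(\rho^+,\rho)=n(\rho,\rho_0)=m_{geom}(\theta_\rho,\theta_{\rho_0})=m_{geom}(\theta_{\rho^+},\theta_\rho).$$
The middle equality follows from Theorem 3.0.2 and the induction hypothesis. On the other hand, Theorem 3.0.2 and Proposition 6.0.1 give $n(\rho^+,\rho)=m_{geom}(\theta_{\rho^+},\theta_\rho)+\beta$. Hence $\beta=0$. $\blacksquare$

### 9.2 Proof of Theorem 2

By 1.3, the integrals converge absolutely, and the right side of Theorem 2 is $m_{geom}(\theta_\pi,\theta_{\sigma^\vee})$. For $r=0$, the result follows from Theorems 3.0.1 and 3.0.2. For arbitrary $r$, apply Proposition 7.0.1 with $\rho=\sigma^\vee$. The case of the pair $(V^+,V)$ shows that each limit exists, and that
$$m(\pi,\sigma)=n(\pi^+,\pi)=m_{geom}(\theta_{\pi^+},\theta_\pi)=m_{geom}(\theta_\pi,\theta_{\sigma^\vee}).\qquad\blacksquare$$

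## 10. An application to the Gross–Prasad conjecture

### 10.1 Hypotheses on $L$-packets

For a packet $\Pi$, put $\theta_\Pi=\sum_{\pi\in\Pi}\theta_\pi$ and $c_\Pi=c_{\theta_\Pi}$. The packets of index $a$ may be empty. As in [B1, 18.1], we assume the following properties, and their analogues for $\Sigma_i,\Sigma_a$.

1. The characters $\theta_{\Pi_i}$ and $\theta_{\Pi_a}$ are stable.
2. If $g_i\in G_i$ and $g_a\in G_a$ are regular semisimple with the same characteristic polynomial, then $\theta_{\Pi_a}(g_a)=(-1)^{\dim V+1}\theta_{\Pi_i}(g_i)$.
3. For each regular nilpotent orbit, exactly one member of $\Pi_i$ has the corresponding Whittaker model.

### 10.2 Proof of Theorem 1

Since $\theta_{\sigma^\vee}=\overline{\theta_\sigma}$, formula 1.2(2) gives $c_{\sigma^\vee}=\overline{c_\sigma}$. By Theorem 2, the sum of the multiplicities is the limit as $s\to0^+$ of
$$\sum_{\flat=i,a}\int_{\Gamma_\flat}c_{\Pi_\flat}\overline{c_{\Sigma_\flat}}\,(D^{H_\flat}D^{G_\flat})^{1/2}\Delta^{s-1/2},$$
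where $\Gamma_\flat$ is the set $\Gamma$ for the pair of index $\flat$.

Let $t\ne1$ lie in $\Gamma_i\sqcup\Gamma_a$. Whichever of $W''_t,V''_t$ has even dimension is hyperbolic. By Witt's theorem, both spaces are therefore determined by their dimensions. So the classes with the same characteristic polynomial as $t$ correspond to the hermitian modules of rank one over the algebra $\prod_{j=1}^kE_j$ of 1.3. These modules are classified by
$$\prod_jF_j^\times/N_{E_j/F_j}(E_j^\times)\simeq\{\pm1\}^k,\qquad k\ge1.$$
By local class field theory, changing one sign changes the discriminant of the underlying hermitian space over $E$. Hence half of these classes lie in $\Gamma_i$ and half in $\Gamma_a$.

The tori $R_t$ attached to these classes are all identified with $\prod_j\ker N_{E_j/F_j}$, compatibly with measures and characteristic polynomials. The discriminants and $\Delta$ depend only on the characteristic polynomial. By 1.2(2) and hypotheses 1 and 2, the integrand is constant on each half. Its two values are opposite, because $\dim V+\dim W$ is odd. So all classes $t\ne1$ cancel, for every $s>0$.

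The class of $1$ lies in $\Gamma_i$. It does not lie in $\Gamma_a$, since one of $G_a,H_a$ is not quasi-split. Its contribution is $c_{\Pi_i}(1)\overline{c_{\Sigma_i}(1)}$, which equals $1$ by 1.2(5) and hypothesis 3. $\blacksquare$
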